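\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ee}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\mcn}{\mathcal N}
\newcommand{\mcg}{\mathcal G}
\newcommand{\mch}{\mathcal H}
\newcommand{\be}{\mathbf e}
\newcommand{\pI}{\mathrm{I}}
\newcommand{\pII}{\mathrm{II}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[A uniformly convex space that is not distortable]{A uniformly convex Banach space that is not distortable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 \textit{Mathematics Subject Classification}. Primary: 46B03, 46B06, 46B20}
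\thanks{\textit{Key words:} Distortion, Dvoretzky's theorem, uniform convexity, determinacy}

\begin{abstract}
We construct a uniformly convex Banach space $X$ with a basis in which an infinite dimensional Dvoretzky--Milman theorem holds: every uniformly continuous function on the unit sphere is almost constant on the sphere of an infinite dimensional, almost Euclidean subspace. In particular, $X$ is not $t$-distortable for any $t>1$. The type $2$ and cotype $2$ constants of $X$ can be made to grow arbitrarily slowly. This is optimal, since Hilbert space is distortable. The stabilizing subspaces are obtained from Borel determinacy.
\end{abstract}
\maketitle

\section{Introduction}

A Banach space $(X,\|\cdot\|)$ is \emph{$t$-distortable}, for $t>1$, if it has an equivalent norm $|\cdot|$ such that every infinite dimensional subspace contains vectors $x,y$ with
$$\|x\|=\|y\|=1\quad\text{and}\quad |x|>t|y|.$$
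It is \emph{distortable} if this holds for some $t>1$, and \emph{arbitrarily distortable} if it holds for all $t>1$.

V.D. Milman's form of Dvoretzky's theorem \cite{Milman} says that a uniformly continuous function on the sphere of an infinite dimensional space is almost constant on the spheres of almost Euclidean subspaces of any finite dimension. Distortion is the obstruction to doing the same in infinite dimensions. There is no such obstruction for norms on $c_0$ and $\ell_1$, by R.C. James \cite{James}, and none for uniformly continuous functions on the sphere of $c_0$, by W.T. Gowers \cite{Go1}. On the other hand, E. Odell and Th. Schlumprecht \cite{OS} showed that $\ell_p$ is arbitrarily distortable for $1<p<\infty$.

It follows from work of Milman and N. Tomczak-Jaegermann \cite{MT}, B. Maurey \cite{Maurey}, Gowers \cite{Go2} and Tomczak-Jaegermann \cite{TJ} that every uniformly convex space has an arbitrarily distortable \emph{subspace}. Maurey points out at the end of \cite{Maurey} that the natural problem is to distort the whole space. He also records the question of Milman and Tomczak-Jaegermann whether a space containing neither $c_0$ nor $\ell_1$ has an arbitrarily distortable subspace, or is even arbitrarily distortable itself. K. Beanland, R. Causey and P. Motakis \cite{BCM} studied ordinal indices $D_t(X)$, suggested by P. Dodos, which measure how hard it is to witness a $t$-distortion of the whole space. Their lower bounds come from $\ell_1$ and $c_0$ spreading models, and they ask for a method that does not depend on these.

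We show that the theorem of Odell and Schlumprecht does not extend to uniformly convex spaces, not even with a small distortion and not even for spaces extremely close to Hilbert space.

\begin{theorem*}
Let $\gamma_k>1$ and $\gamma_k\to\infty$. There is a uniformly convex Banach space $X$ with a basis that has the following properties.
\begin{enumerate}[(i)]
\item If $S_X=A_1\cup\dots\cup A_q$ and $\delta>0$, then there are $i\le q$ and an infinite dimensional block subspace $Y$, $(1+\delta)$-isomorphic to $\ell_2$, such that every point of $S_Y$ is within $\delta$ of $A_i$.
\item For all $k$ and all $x_1,\dots,x_k\in X$,
$$\gamma_k^{-1}\sum_{i=1}^k\|x_i\|^2\le \mathbb E\Bigl\|\sum_{i=1}^k\pm x_i\Bigr\|^2\le\gamma_k\sum_{i=1}^k\|x_i\|^2 .$$
\end{enumerate}
In particular, $X$ is not distortable.
\end{theorem*}

Thus $X$ has the Ramsey property that Gowers found in $c_0$, with Hilbert space as the monochromatic subspace. Every equivalent norm on $X$ is almost Euclidean on an infinite dimensional subspace, and $D_t(X)=\omega_1$ for every $t>1$. The theorem is sharp in two respects. If $(\gamma_k)$ were bounded, $X$ would be isomorphic to $\ell_2$ by Kwapie\'n's theorem \cite{Kw}, and (i) would fail by \cite{OS}. Also, a space all of whose subspaces have the Ramsey property is $c_0$-saturated \cite[Theorem 1.1]{OS}.

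The idea of the proof is as follows. Two players build two vectors, one each, out of very small pieces. The norm is designed so that the two vectors always end up close. By determinacy the first player can force his vector into some $A_i$. We then face his strategy in many plays at once, arranged so that our own vectors fill out the sphere of a subspace. Linking all these vectors threatens both to collapse the norm and to destroy uniform convexity. We prevent this by letting each player demand smaller pieces from all plays within a fixed distance of his own, and by giving the links exactly finite range.

Several ideas are borrowed. Games in which the players control the two sides of an edge of a tree, and in which many strategies are run together, come from A. Marks \cite{Marks}. Labelling each coordinate by its entire past goes back to Maurey and H.P. Rosenthal \cite{MR}. Our quadratic forms are a matrix valued relative of the uniformly bounded representations of T. Pytlik and R. Szwarc \cite{PS}, and the almost symmetric nilpotent matrices in them are classical (see \cite{Kahan}). A superreflexive space whose sphere does not embed uniformly into Hilbert space was recently constructed in \cite{Sphere}. That example shows that the uniform homeomorphisms used in \cite{OS} are not available in general; we do not use it.

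Section 2 introduces the combinatorial objects and states the properties required of the norm. Section 3 treats the game. In Section 4 we deduce the main theorem and its consequences. The norm is constructed in the last section.

\section{Notation, histories, basic facts}

\subsection{Notation and terminology}
Spaces are real, and $S_X$ is the unit sphere of $X$. In a forest, $d$ is the graph distance, which is infinite between different components, and $B(a,r)$ is the subtree of vertices within distance $r$ of $a$. A \emph{branch} at a vertex $u$ of a tree is a component of the complement of $u$, together with the edge joining it to $u$.

\subsection{Histories}
The definitions below depend on an integer $R\ge2$ and on positive rationals $\eta_m$, $m\ge1$, with $\eta_1\le1/4$ and $\eta_{m+1}\le\eta_m/2$.

A \emph{state} is a finite tree with the following data. Each vertex $u$ has positive integer \emph{levels} $\la_r(u)$, $0\le r\le4R$. Each end $u$ of each edge $e$ has a rational \emph{slope} $\alpha(u,e)$ and a rational \emph{load}. The \emph{level} $\la(e)$ of an edge is the larger of the values of $\la_{4R}$ at its ends, and its \emph{mesh} is $\eta_{\la(e)}$. The initial state is a single edge, with all levels and slopes equal to $1$ and both loads equal to $0$. A vertex $u$ can perform two kinds of operation.

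\smallskip
\noindent\emph{Emission.} It chooses a rational \emph{mass} $c>0$ and adds $\alpha(u,e)^2c$ to its load on every edge $e$ at $u$. No load may exceed the mesh of its edge. On each edge where both loads now equal the mesh, a round is \emph{completed} and both loads are reset to $0$.

\smallskip
\noindent\emph{Declaration.} It chooses an integer $m$ larger than all levels present. Each branch at $u$ is replaced by one or more copies of itself, carrying the same data, so that the new degree of $u$ is at most $m$. Then $u$ chooses new slopes with $1/m\le|\alpha(u,e)|\le1$, and $\la_r(v)$ is set equal to $m$ whenever $d(u,v)\le r$. On each edge whose level has changed, the current round is \emph{abandoned} and both loads are reset to $0$.

\smallskip
A \emph{history} is a finite sequence of operations starting from the initial state. There are countably many histories. By induction, every state that they reach satisfies
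\begin{equation}\label{levels}
\begin{gathered}
\deg u\le\la_0(u),\qquad 1/\la_0(u)\le|\alpha(u,e)|\le1,\\
\la_r(u)\le\la_{r+1}(v)\quad\text{if }d(u,v)\le1\text{ and }r<4R.
\end{gathered}
\end{equation}

Let $\Gamma_t$ be the disjoint union of the final trees of all histories of length $t$. Undoing the last operation, and sending each copy to its original, defines a map $\pi:\Gamma_t\to\Gamma_{t-1}$. It sends edges to edges, so it does not increase distances. Moreover,
\begin{equation}\label{iso}
\parbox{0.85\textwidth}{$\pi$ is isometric on $B(a,r)$ unless the last operation in the history of $a$ is a declaration by a vertex within distance $r$ of $a$.}
\end{equation}
We always follow vertices and edges back in time by means of $\pi$. A \emph{thread} is a sequence $s=(s_t)_{t\ge0}$ of vertices $s_t\in\Gamma_t$ with $\pi s_t=s_{t-1}$. Every vertex lies on a thread, since a declaration is always possible.

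The \emph{weight} of an end of an edge is the sum of $\alpha^2c$ over its past emissions, where $\alpha$ is its slope on that edge at the time of the emission.

\begin{lemma}\label{drift}
If an edge has level at least $m$ at time $t'$, then the weights gained by its two ends between $t'$ and a later time differ by at most $3\eta_m$.
\end{lemma}

\begin{proof}
A round that is begun and completed in this period adds the same weight to both ends. The round in progress at time $t'$ contributes at most $\eta_m$ to the difference. The remaining rounds are abandoned or unfinished. They have distinct levels, so they contribute at most $\sum_{j\ge m}\eta_j\le2\eta_m$.
\end{proof}

\subsection{Nodes and the spaces $U_{\ee,\varphi}$}
A \emph{node} is a history whose last operation is an emission. A node $\nu$ has a length $t(\nu)$, a mass $c(\nu)$ and an emitting vertex in $\Gamma_{t(\nu)}$, whose levels we denote by $\la_r(\nu)$. It is a \emph{node of the thread $s$} if this vertex is $s_{t(\nu)}$. Let $\mcn$ be the set of nodes. We list $\mcn$ in a sequence so that each node comes after the nodes that are initial segments of it. Let $(\be_\nu)$ be the unit vectors of $c_{00}(\mcn)$, and let $\|\cdot\|_2$ be the Euclidean norm.

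A vector $x\in c_{00}(\mcn)$ is \emph{tame on $s$} if it is supported on the nodes of $s$, $\|x\|_2\le2$, and $x(\nu)^2\le c(\nu)$ for all $\nu$.

Two threads $s,s'$ form a \emph{fair pair} if they are adjacent at all times and their weights on the edge joining them tend to infinity. In that case we put
$$x_{s,s'}=\sum_\nu\alpha(\nu)\sqrt{c(\nu)}\,\be_\nu .$$
Here $\alpha(\nu)$ is the slope of $s$ on this edge when $\nu$ is emitted, and the sum runs over the nodes of $s$ up to and including the one at which its weight first reaches $1$. This vector is tame on $s$, and $1\le\|x_{s,s'}\|_2^2\le1+\eta_1$.

The next proposition is proved in Section 5.

\begin{proposition}\label{space}
Let $0<\ee\le1/100$. Let $\varphi:\{0,1,\dots\}\to[1,\infty)$ be non-decreasing and unbounded, with $\varphi(0)=1$ and $\varphi(j+k)\le\varphi(j)\varphi(k)$. There are $R$, $(\eta_m)$ and a norm on $c_{00}(\mcn)$, with completion $U_{\ee,\varphi}$, such that:
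\begin{enumerate}[(i)]
\item $(\be_\nu)$ is a basis of $U_{\ee,\varphi}$ with constant at most $(1+\ee)\sqrt{\varphi(1)}$.
\item For any $x_1,\dots,x_k$, each of $\mathbb E\|\sum\pm x_i\|^2$ and $\sum\|x_i\|^2$ is at most $(1+\ee)^2\varphi(k)$ times the other.
\item If $x$ is tame on a thread, then $\|x\|_2\le\|x\|\le(1+2\ee)\|x\|_2+2\ee$.
\item If $s,s'$ is a fair pair, then $\|x_{s,s'}-x_{s',s}\|\le9\ee$.
\end{enumerate}
\end{proposition}

\section{A game and its stabilizing subspaces}

Fix $U=U_{\ee,\varphi}$ and a set $A\subset S_U$. We define a game $G(A)$ between players I and II, in which I moves first.

The players extend a history, starting from the initial state. At each moment one edge of the current tree is \emph{marked}, and its ends are labelled I and II. Deleting this edge divides the tree into the \emph{sides} of the two players. A move of a player $P$ is a finite sequence of operations, each performed by a vertex on his side. After each operation he chooses a $\pi$-preimage of the marked edge to be the new marked edge, and its ends inherit their labels. At the end of the move $P$ must be \emph{waiting}, which means that his load on the marked edge equals its mesh. A player who cannot move loses.

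An infinite play determines two adjacent threads $s^{\pI}$ and $s^{\pII}$. By Lemma \ref{drift}, their weights either both tend to infinity or are both bounded. We call the play \emph{fair} in the first case and \emph{stalled} in the second. In a fair play put
$$x_{\pI}=x_{s^{\pI},s^{\pII}},\qquad x_{\pII}=x_{s^{\pII},s^{\pI}}.$$
Player I wins a fair play if and only if $x_{\pI}/\|x_{\pI}\|\in A$.

The two players are never waiting at the same time. Hence every move after the first either completes or abandons a round on the marked edge. If the level of that edge is eventually constant, the play is therefore fair. So a stalled play contains infinitely many declarations within distance $4R$ of the marked edge. Let $r_P$ be the least $r$ such that infinitely many declarations are made on the side of $P$ at distance $r$ from his end of the marked edge, with $r_P=\infty$ if there is no such $r$. In a stalled play at least one of $r_{\pI},r_{\pII}$ is finite. Player I wins a stalled play if and only if $r_{\pI}\ge r_{\pII}$. In particular, a player whose number is strictly smaller than his opponent's loses.

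There are countably many moves, and in a fair play $x_{\pI}$ is determined after finitely many of them. The winning condition is therefore Borel, whatever the set $A$. By Martin's theorem \cite{Martin}, one of the players has a winning strategy in $G(A)$.

For $j\ge1$ fix a finite set $\Lambda_j$ of non-zero rationals in $[-1,1]$ such that for every $b\in[-1,1]$ there is $a\in\Lambda_j$ with $|a|\ge|b|$ and $|a-b|\le\ee^22^{-j}$. We take $1\in\Lambda_j$.

\begin{lemma}\label{builder}
Suppose that $\Sigma_1,\dots,\Sigma_q$ are winning strategies for the same player $P'$ in games $G(A_1),\dots,G(A_q)$, where $q=1$ if $P'=\pI$. Let $P$ be the other player. There are a thread $s$ and a partition of its nodes into successive finite sets $J_1,J_2,\dots$, each of total mass $1$, with the following property. For each $i\le q$ and each $(a_j)\in\prod\Lambda_j$ that is eventually equal to $1$, there is a fair play consistent with $\Sigma_i$ in which the thread of $P$ is $s$ and his slope at the nodes of $J_j$ is $a_j$.
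\end{lemma}

\begin{proof}
We build one infinite history and follow a vertex $u$ through it. The successive positions of $u$ form $s$. If $P'=\pI$, we first let $\Sigma_1$ make its opening move. In either case $u$ starts as the end of the marked edge belonging to $P$, and it has degree $1$.

Each edge at $u$ will be the marked edge of a partial play against one of the strategies. In that play, everything done since the last move of $P'$ counts as part of the current move of $P$.

Stage $j$ begins with a declaration by $u$. It replaces each of its branches by $|\Lambda_j|$ copies, one for each slope in $\Lambda_j$. At stage $1$ it makes $q|\Lambda_1|$ copies instead, one for each strategy and slope. Each play splits accordingly. Then we repeat the following step until $u$ has emitted total mass $1$ in this stage.
\begin{itemize}
\item If $u$ is waiting on some edge, we end the move of $P$ in the corresponding play and let the strategy respond.
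\item Otherwise $u$ emits the largest mass allowed by its loads and by the mass that remains to be emitted in this stage.
\end{itemize}
The operations in a response on an edge $e$ take place beyond $e$, as seen from $u$. They may duplicate the whole side of $e$ containing $u$. In that case the strategy's choice of marked edge selects one copy of this side, and we take $u$ and its other edges in that copy. In every other play, these operations are performed on the side of $P$, so they are legal parts of his move.

We claim that the stage ends. Each emission of $u$, except possibly the last one of the stage, brings its load on some edge up to the mesh. This can happen at most twice on each edge between consecutive responses. So if the stage does not end, the finite set $\mathcal P$ of plays that receive infinitely many responses is non-empty. These plays are stalled, because the weights of $u$ stay bounded.

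After the start of the stage $u$ makes no declarations. Hence every later declaration on the side of $P$ in a play $p\in\mathcal P$ is part of a response in another play $p'$. Its distance from $u$ is one more than its distance from the end of $P'$ in $p'$. Consequently
$$r_P(p)\ge1+\min_{p'\in\mathcal P}r_{P'}(p')\qquad(p\in\mathcal P).$$
The minimum is finite, since one of $r_P(p)$ and $r_{P'}(p)$ is finite. A play $p$ that attains it has $r_{P'}(p)<r_P(p)$, so it is lost by $P'$. This is impossible, as $P'$ follows a winning strategy.

Let $J_j$ be the set of nodes emitted by $u$ in stage $j$. A choice of $i$ and $(a_j)$ selects one edge at $u$ in each stage. If $a_j=1$ for large $j$, the weight of $u$ on this edge tends to infinity. By Lemma \ref{drift} so does the weight of the other end, which emits only during responses in this play. Thus the play is infinite and fair.
\end{proof}

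\begin{theorem}\label{stable}
If $S_U=A_1\cup\dots\cup A_q$, then there are $i\le q$ and a block sequence $(y_j)$ in $U$ such that
$$\|b\|_2\le\Bigl\|\sum_jb_jy_j\Bigr\|\le(1+4\ee)\|b\|_2\qquad(b\in c_{00}),$$
and every unit vector in the closed span of $(y_j)$ has distance at most $32\ee$ from $A_i$.
\end{theorem}

\begin{proof}
Given sets $J_j$ as in Lemma \ref{builder}, write $y_j=\sum_{\nu\in J_j}\sqrt{c(\nu)}\,\be_\nu$.

Suppose that II has a winning strategy in every $G(A_i)$. Apply the lemma to these $q$ strategies, with all $a_j=1$. In each of the resulting plays $x_{\pI}=y_1$. Thus $y_1/\|y_1\|$ belongs to no $A_i$, which is absurd. So I has a winning strategy in some $G(A_i)$. We apply the lemma to this strategy.

Let $x=\sum_{j\le n}b_jy_j$ with $\|b\|_2=1$. Then $x$ is tame on $s$ and $\|x\|_2=1$, so $1\le\|x\|\le1+4\ee$ by Proposition \ref{space}(iii). For $j\le n$ choose $a_j\in\Lambda_j$ with $|a_j|\ge|b_j|$ and $|a_j-b_j|\le\ee^22^{-j}$, and put $a_j=1$ for $j>n$. Consider the corresponding fair play, and let $z=\sum_{j\le n}a_jy_j$. We have $\|z-x\|_2\le\ee^2$ and $\|z\|_2\ge1$. Hence $x_{\pII}$ is the restriction of $z$ to an initial part of its support, and
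$$\|z-x_{\pII}\|_2^2\le(1+\ee^2)^2-1\le3\ee^2.$$
Both $z-x$ and $z-x_{\pII}$ are tame on $s$. Parts (iii) and (iv) of Proposition \ref{space} give
$$\|x-x_{\pI}\|\le\|x-z\|+\|z-x_{\pII}\|+\|x_{\pII}-x_{\pI}\|\le3\ee+4\ee+9\ee.$$
Since $\|x\|\ge1$, the vector $x/\|x\|$ is within $32\ee$ of $x_{\pI}/\|x_{\pI}\|$. The latter belongs to $A_i$ because I wins the play.
\end{proof}

\section{The main theorem and distortion indices}

\begin{proof}[Proof of the main theorem]
By decreasing the $\gamma_k$, we may assume that they are non-decreasing and that $\gamma_2<2$. Put
$$\varphi(k)=\inf\bigl\{(\gamma_{k_1}\cdots\gamma_{k_r})^{1/4}:r\ge0,\ k_1+\dots+k_r\ge k\bigr\}.$$
Then $\varphi$ is non-decreasing and submultiplicative, $\varphi(0)=1$, and $\varphi(k)\le\gamma_k^{1/4}$. It is unbounded, because for large $k$ either $r$ or some $k_i$ is large. Choose $\ee_n\downarrow0$ with $\ee_1\le1/100$ and $(1+\ee_1)^2\le\gamma_1^{1/4}$, and let
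$$X_0=\Bigl(\bigoplus_nU_{\ee_n,\varphi}\Bigr)_{\ell_2}.$$
By Proposition \ref{space}(i), interlacing the bases of the summands gives a basis of $X_0$. By Proposition \ref{space}(ii), $X_0$ has property (ii) of the theorem with $\sqrt{\gamma_k}$ in place of $\gamma_k$. It has property (i) by Theorem \ref{stable}, applied to a summand with $\ee_n$ small.

Property (i) passes to every equivalent norm $|\cdot|$. Indeed, suppose that sets $A_i$ cover the sphere of $|\cdot|$. Colour $x\in S_{X_0}$ by an index $i$ with $x/|x|\in A_i$ and by the integer part of $|x|/\delta'$. Apply (i) to this finite colouring with tolerance $\delta'$. The maps $x\mapsto|x|$ and $x\mapsto x/|x|$ are Lipschitz on $S_{X_0}$. So, if $\delta'$ is small enough, the resulting subspace is $(1+\delta)$-isomorphic to $\ell_2$ in the norm $|\cdot|$, and its $|\cdot|$-sphere is within $\delta$ of one $A_i$.

For unit vectors $x,y\in X_0$ we have $\min_\pm\|x\pm y\|^2\le2\sqrt{\gamma_2}<4$, so $X_0$ is uniformly non-square. By the theorem of James and Enflo \cite{James,Enflo}, such a space has an equivalent uniformly convex norm $\|\cdot\|_{u}$. We scale it so that $\|x\|_u^2\le(\sqrt{\gamma_1}-1)\|x\|^2$. Let $X$ be $X_0$ with the norm $(\|x\|^2+\|x\|_u^2)^{1/2}$. This norm is uniformly convex and has properties (i) and (ii). The last assertion of the theorem is contained in the corollary below.
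\end{proof}

Recall that a subset of $S_X$ is \emph{asymptotic} if it has distance zero from every infinite dimensional subspace. The index $D_t(X)$ of \cite{BCM} is the least countable $\xi$ for which some equivalent norm has its $t$-distortion witnessed, in every normalized block sequence, on a set from the Schreier family $\mathcal S_\xi$. It is $\omega_1$ if there is no such $\xi$.

\begin{corollary}
Let $X$ be the space of the main theorem and let $\delta>0$.
\begin{enumerate}[(i)]
\item If $f$ is a uniformly continuous map from $S_X$ to a compact metric space, then there is a block subspace $Y$, $(1+\delta)$-isomorphic to $\ell_2$, such that $f(S_Y)$ has diameter less than $\delta$.
\item Any two asymptotic subsets of $S_X$ have distance zero.
\item No Banach space containing an isomorphic copy of $X$ is distortable.
\item $D_t(X)=\omega_1$ for every $t>1$.
\end{enumerate}
\end{corollary}

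\begin{proof}
For (i), cover the range by finitely many sets of diameter less than $\delta/2$, and apply the main theorem to their preimages with a small tolerance. For (ii), apply (i) to the distance from one of the two sets. For (iii) and (iv), apply (i) to the relevant norms restricted to $S_X$.
\end{proof}

The following questions are left open.

\begin{problem}
Is there a non-distortable space of type $2$? Is there a non-distortable weak Hilbert space?
\end{problem}

\begin{problem}
For which separable uniformly convex spaces $Y$ is there a separable uniformly convex space $X$ such that every finite colouring of $S_X$ is almost constant on an almost isometric copy of $Y$?
\end{problem}

\section{The spaces $U_{\ee,\varphi}$}

It remains to prove Proposition \ref{space}. We attach a quadratic form to every finite set of threads. These forms will be almost increasing with the set, which is what makes the norm built from them almost Euclidean.

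\subsection{The parameters}
We write $|\cdot|$ for the Euclidean norm of $\mathbb R^R$.

\begin{lemma}\label{matrix}
There are $R\ge2$, real $R\times R$ matrices $N$ and $D$, and a unit vector $\zeta\in\mathbb R^R$ with the following properties. We have $N^R=0$ and $\|N\|<1$. The matrix $D$ is symmetric and invertible, with $\|D\|\le1$. We have $|D\zeta|\le\ee$ and $|\zeta-N^T\zeta|\le\ee$. Finally, the function $\psi(a,b)=|D^{-1}(b-Na)|^2-|b|^2$ satisfies
\begin{equation}\label{sym}
|\psi(a,b)-\psi(b,a)|\le\frac\ee2(1-\|N\|)^2\bigl(|a|^2+|b|^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $B_{ij}=1/(i-j)$ for $i>j$, and $B_{ij}=0$ otherwise. By Hilbert's inequality $\|B-B^T\|<4$. The symmetric matrix $B+B^T$ has non-negative entries, so its norm $\beta$ is an eigenvalue. Testing on a constant vector shows that $\beta\to\infty$ as $R\to\infty$. Put
$$\rho=\sqrt{1-\ee^2},\qquad N=\frac{2\rho}\beta B,\qquad C=\frac\rho\beta(B+B^T),\qquad D=(1-C^2)^{1/2}.$$
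Let $\zeta$ be a unit vector with $C\zeta=\rho\zeta$. Then $|D\zeta|=\ee$, $|\zeta-C\zeta|\le\ee^2$ and $\|D^{-1}\|=1/\ee$. The expression
$$|D^{-1}(b-Ca)|^2-|b|^2=\langle D^{-2}C^2a,a\rangle-2\langle D^{-2}Ca,b\rangle+\langle D^{-2}C^2b,b\rangle$$
is symmetric in $a$ and $b$. Since $\|C\|=\rho$ and $\|N-C\|<4/\beta$, all the assertions hold when $R$ is large.
\end{proof}

Fix these objects. Put
$$W_m=4R^2\ee^{-2}m^R,\qquad K_m=2R(4m^2)^{R+1},\qquad g_n=\sqrt{\varphi(n)}.$$
Choose the meshes so that $\eta_1\le\ee^2/4$, $\eta_{m+1}\le\eta_m/2$ and
\begin{equation}\label{mesh}
\sum_{m\ge1}W_m\min\{4,\,4^{n+3}K_m\eta_m\}\le\ee^2g_n\qquad(n\ge0).
\end{equation}
This is possible. For each $m$ we have $4W_m\le2^{-m}\ee^2g_n$ for all but finitely many $n$, and the remaining $n$ are dealt with by taking $\eta_m$ small.

\subsection{Links and frames}
A \emph{link} is a completed round. Formally, it is an edge $e\in\Gamma_{t_1}$ on which the last operation has completed a round. Write $e_t=\pi^{t_1-t}e$. Let $t_0<t_1$ be the last earlier time at which the loads on $e_t$ were reset, or $t_0=0$ if there is none. The \emph{steps} of the link are the integers $t\in(t_0,t_1]$. At none of them is a declaration made within distance $4R$ of an end of $e_t$. So the levels of the two ends, their slopes and the mesh $\mu$ are constant during the link.

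Each end defines a \emph{half} of the link, namely the vector $\mu^{-1/2}\sum\alpha\sqrt{c(\nu)}\,\be_\nu$, where the sum is over the nodes emitted by that end at the steps of the link. The two halves are disjointly supported unit vectors of $\ell_2(\mcn)$. The nodes in their supports are the \emph{nodes of the link}.

\begin{definition}
A \emph{frame} is a pair $F=(S,Z)$, where $S$ is a non-empty finite set of threads and $Z$ is a finite set of positive integers. It has \emph{order at most $n$} if $|S|,|Z|\le2^n$. Inclusions and unions of frames are taken coordinatewise.
\begin{enumerate}[(i)]
\item An integer $t\ge1$ is a \emph{cut} if $t\in Z$, or if $d(s_{t-1},s'_{t-1})\le2R<d(s_t,s'_t)$ for some $s,s'\in S$.
\item $H_t$ is the union of the subtrees $B(s_t,R)$, $s\in S$.
\item A link is \emph{visible} if its edge at the time $t_1$ of completion is an edge of $H_{t_1}$. It is \emph{active} if it is visible and none of its steps is a cut.
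\item A node $\nu$ is \emph{exceptional} if there are visible links $\ell_1,\dots,\ell_j$, with $j\le R$ and not all active, such that $\nu$ is a node of $\ell_1$ and consecutive links have a common node.
\end{enumerate}
\end{definition}

Since $d(s_t,s'_t)$ is non-decreasing in $t$, a frame of order at most $n$ has at most $2\cdot4^n$ cuts. Enlarging a frame enlarges its sets of cuts, of visible links and of exceptional nodes. The edge $e_t$ of a visible link lies in $H_t$ for all $t\le t_1$.

\begin{lemma}\label{rigid}
Let $t$ be a step of a visible link, let $a$ be an end of $e_t$, and suppose that $t$ is not a cut.
\begin{enumerate}[(i)]
\item For every $s\in S$, $\min\{d(a,s_t),R+1\}=\min\{d(\pi a,s_{t-1}),R+1\}$.
\item $a$ is the only vertex of $H_t$ that is mapped to $\pi a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $s'\in S$ with $d(a,s'_t)\le R$. Let $s\in S$ satisfy $d(\pi a,s_{t-1})\le R$. Then $d(s_{t-1},s'_{t-1})\le2R$. As $t$ is not a cut, $d(s_t,s'_t)\le2R$, and so $B(s_t,R)\subset B(a,4R)$. By \eqref{iso}, $\pi$ is isometric on $B(a,4R)$. This proves (i) for such $s$; for the other $s$ both sides equal $R+1$. If $a'\in B(s_t,R)$ and $\pi a'=\pi a$, then $s$ is of the kind just considered. Hence $a'\in B(a,4R)$ and $a'=a$.
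\end{proof}

An \emph{orientation} of a set of links names one half $\sigma_\ell$ of each link $\ell$ the \emph{parent} and the other half $\tau_\ell$ the \emph{child}, in such a way that the children have pairwise disjoint supports.

\begin{lemma}\label{orient}
A node $\nu$ belongs to at most $\la_0(\nu)$ active links. For each $s\in S$ there is an orientation of the active links in which no node of $s$ lies in the support of a child.
\end{lemma}

\begin{proof}
Suppose that two active links have a common step and the same edge at that step. By Lemma \ref{rigid}(ii) they have the same edge at each later step until the round is completed, so they are equal. The first assertion now follows from \eqref{levels}.

Order $S$ with $s$ first. The \emph{root} of a component of $H_t$ is $s'_t$, where $s'$ is the first thread passing through that component. The \emph{child end} of an edge of $H_t$ is the end farther from the root. Two balls of radius $R$ meet exactly when their centres are within distance $2R$. So if $t$ is not a cut, the components of $H_t$ and of $H_{t-1}$ induce the same partition of $S$, and $\pi$ maps roots to roots.

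Let $t$ be a step of an active link, let $b$ be the child end of $e_t$, and let $a$ be the other end. The path from $a$ to the root lies in $H_t$ and avoids $b$. By Lemma \ref{rigid}(ii), its image avoids $\pi b$. Thus $\pi b$ is the child end of $e_{t-1}$. The child end is therefore the same throughout the link, and we call its half the child. A vertex of $H_t$ is the child end of at most one edge, and a root is the child end of none. Together with the first paragraph, this proves the second assertion.
\end{proof}

For a frame $F$ and $x\in c_{00}(\mcn)$ put
$$T_F(x)=\sum_{\nu\text{ exceptional}}W_{\la_R(\nu)}\,x(\nu)^2 .$$

\begin{lemma}\label{small}
If $F=(S,Z)$ has order at most $n+2$ and $x$ is tame on some $s\in S$, then $T_F(x)\le\ee^2g_n$.
\end{lemma}

\begin{proof}
Let $\nu$ be an exceptional node of $s$ with $\la_R(\nu)=m$. Choose links $\ell_1,\dots,\ell_j$ as in the definition, with only $\ell_j$ inactive. Let $z<z'$ be the consecutive elements of $\{0,\infty\}\cup\{\text{cuts}\}$ such that $t(\nu)\in J=[z,z')$. All the steps of $\ell_1,\dots,\ell_{j-1}$ lie in $J$. The link $\ell_j$ has a step in $J$, and it has $z$ or $z'$ as a step. Hence the steps of these links that lie in $J$ form an interval $I$, which contains $t(\nu)$ and one of $z$ and $z'-1$. In the first case $z$ is a cut, and in the second case $z'$ is a cut.

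By Lemma \ref{rigid}(i) and induction on $i$, at every step $t\in J$ of $\ell_i$ both ends of its edge are within distance $i\le R$ of $s_t$. It follows that no declaration is made within distance $R$ of $s_t$ at a step $t\in I$. So $\la_R(s_t)=m$ for $t\in I$, and also at the time just before $I$. By \eqref{levels}, at these times every vertex of $B(s_t,R)$ has slopes of modulus at least $1/m$, and every edge of $B(s_t,R)$ has level at least $m$.

Fix $i$, and let $(t',t'']$ be the steps of $\ell_i$ in $J$. At time $t''$ join an end of the edge of $\ell_i$ to $s_{t''}$ by a path of length at most $R$, and follow this path back by $\pi$. It stays in $B(s_t,R)$. For a vertex $v$ of the path let $c_v$ be the mass that it emits during $(t',t'']$. The first vertex remains within one round of $\ell_i$, so for it $c_v\le m^2\eta_m$. For consecutive vertices $v,w$, Lemma \ref{drift} gives $c_w\le m^2(c_v+3\eta_m)$. Therefore $s$ emits mass at most $(4m^2)^{R+1}\eta_m$ during $(t',t'']$. During $I$ it emits at most $R$ times as much, that is, at most $K_m\eta_m/2$.

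We have shown that $\nu$ lies in an interval of time that starts at a cut or ends just before one, and during which $s$ emits mass at most $K_m\eta_m/2$. Intervals of the same kind at the same cut are nested. So the exceptional nodes of $s$ with $\la_R(\nu)=m$ have total mass at most $K_m\eta_m$ times the number of cuts. There are at most $4^{n+3}$ cuts. Since $x(\nu)^2\le c(\nu)$ and $\|x\|_2^2\le4$, the lemma follows from \eqref{mesh}.
\end{proof}

\subsection{The quadratic forms}
We consider finitely supported functions $f:\mcn\to\mathbb R^R$, and write $f(x)=\sum x(\nu)f(\nu)$ and $\|f\|^2=\sum|f(\nu)|^2$. Let $\mcg$ be an oriented set of links, all active for some frame. Define
$$(Lf)(\nu)=\sum_{\ell\in\mcg}\tau_\ell(\nu)\,Nf(\sigma_\ell).$$
This is a scalar operator tensored with $N$, so $L^R=0$ and $1-L$ is invertible. Put $h=(1-L)f$. Then $h(\tau_\ell)=f(\tau_\ell)-Nf(\sigma_\ell)$, and $h(x)=f(x)$ whenever $x$ is orthogonal to all the children. The \emph{energy} of $f$ can therefore be written in two ways:
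\begin{equation}\label{energy}
\begin{split}
E(f)&=\|f\|^2+\sum_{\ell\in\mcg}\psi\bigl(f(\sigma_\ell),f(\tau_\ell)\bigr)\\
&=\|h\|^2+\sum_{\ell\in\mcg}\bigl(|D^{-1}h(\tau_\ell)|^2-|h(\tau_\ell)|^2\bigr).
\end{split}
\end{equation}
The terms of the last sum are non-negative, and the children are orthonormal. Hence
\begin{equation}\label{lower}
\|h\|^2\le E(f),\qquad\sum_{\ell\in\mcg}|D^{-1}h(\tau_\ell)|^2\le E(f).
\end{equation}

\begin{lemma}\label{change}
\begin{enumerate}[(i)]
\item If $E'$ is the energy for another orientation of $\mcg$, then $E'\le(1+\ee)E$.
\item $\sum_\nu\la_R(\nu)^{-R}|f(\nu)|^2\le R^2\|h\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\mathcal R$ be the set of links that are reversed, and keep the notation $\sigma_\ell,\tau_\ell$ for the first orientation. The vectors $\sigma_\ell$, $\ell\in\mathcal R$, are children in the second orientation. So they have disjoint supports, and these supports do not meet that of any $\tau_{\ell'}$ with $\ell'\notin\mathcal R$. Consequently, for $\ell\in\mathcal R$,
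$$f(\sigma_\ell)=h(\sigma_\ell)+\sum_{\ell'\in\mathcal R}\langle\sigma_\ell,\tau_{\ell'}\rangle Nf(\sigma_{\ell'}),\qquad f(\tau_\ell)=h(\tau_\ell)+Nf(\sigma_\ell).$$
Let $a^2=\sum_{\mathcal R}|f(\sigma_\ell)|^2$ and $b^2=\sum_{\mathcal R}|f(\tau_\ell)|^2$. Both families of halves are orthonormal, so both $a$ and $b$ are at most $\|h\|+\|N\|a$. Thus $a,b\le\|h\|/(1-\|N\|)$. The first formula in \eqref{energy}, together with \eqref{sym}, gives $|E'(f)-E(f)|\le\ee\|h\|^2\le\ee E(f)$.

(ii) For $0\le r\le R$ put $\|f\|_{(r)}^2=\sum\la_r(\nu)^{-r}|f(\nu)|^2$. These norms decrease with $r$, and $\|f\|_{(0)}=\|f\|$. Let $r<R$ and $\ell\in\mcg$. The level $\la_r$ has a constant value $m$ on the support of $\sigma_\ell$, and $\la_{r+1}\ge m$ on the support of $\tau_\ell$ by \eqref{levels}. So the contribution of $\ell$ to $\|Lf\|_{(r+1)}^2$ is at most
$$m^{-r-1}|f(\sigma_\ell)|^2\le\sum_{\nu\in\operatorname{supp}\sigma_\ell}\la_r(\nu)^{-r-1}|f(\nu)|^2 .$$
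By Lemma \ref{orient}, each $\nu$ occurs in at most $\la_r(\nu)$ of these sums. Hence $\|Lf\|_{(r+1)}\le\|f\|_{(r)}$. Applying this to the terms of $f=\sum_{r<R}L^rh$ gives $\|f\|_{(R)}\le R\|h\|$.
\end{proof}

Let $F=(S,Z)$ be a frame. For a node $\nu$, let $\delta_S(\nu)$ be the minimum of $R$ and the distances from its emitting vertex to the vertices $s_{t(\nu)}$, $s\in S$. Let $\mch_S$ be the space of finitely supported $f$ such that
$$f(\nu)\in N^{\delta_S(\nu)}\mathbb R^R\quad\text{for all }\nu.$$
Such an $f$ vanishes where $\delta_S=R$. By Lemma \ref{rigid}(i), $\delta_S$ is constant on the support of each half of an active link, and its two values differ by at most $1$. Thus $L$ preserves $\mch_S$ whenever $\mcg$ consists of links active for $F$.

Fix one of the orientations from Lemma \ref{orient}, and let $E_F$ be the resulting energy for the set of all active links. Define
$$P_F(x)=\sup\bigl\{\langle f(x),\zeta\rangle^2:f\in\mch_S,\ E_F(f)\le1\bigr\},\qquad Q_F=P_F+T_F .$$
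The supremum is finite by Lemma \ref{change}(ii). It is the squared norm of a functional on an inner product space, and this functional depends linearly on $x$. So $P_F$ and $Q_F$ are positive semidefinite quadratic forms on $c_{00}(\mcn)$.

\begin{lemma}\label{mono}
If $F\subset F'$, then $Q_F\le(1+\ee)^2Q_{F'}$.
\end{lemma}

\begin{proof}
Write $F=(S,Z)$ and $F'=(S',Z')$. Let $\mcg$ and $\mcg'$ be their sets of active links, and let $\mcg_0=\mcg\cap\mcg'$. Give $\mcg_0$ the orientation inherited from $\mcg$. Let $L$ and $L_0$ be the operators of $\mcg$ and $\mcg_0$, and let $E_0$ be the energy of $\mcg_0$.

Take $f\in\mch_S$ with $E_F(f)\le1$, and put
$$h=(1-L)f,\qquad f'=(1-L_0)^{-1}h .$$
Then $f'\in\mch_S\subset\mch_{S'}$. The second formula in \eqref{energy} gives $E_0(f')\le E_F(f)\le1$.

Suppose that a link in $\mcg'$ has a node in the support of $f'$. At that step one of its ends is within distance $R-1$ of a thread in $S$. By Lemma \ref{rigid}(i), applied to $F'$, this remains so until the link is completed. The link is therefore visible for $F$, and so it belongs to $\mcg_0$. By the first formula in \eqref{energy}, $E_{F'}(f')$ is then the energy of $f'$ for $\mcg_0$ with the orientation inherited from $\mcg'$. Lemma \ref{change}(i) gives $E_{F'}(f')\le1+\ee$.

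Next,
$$f-f'=\sum_{r<R}L_0^r(L-L_0)f .$$
The links in $\mcg\setminus\mcg_0$ are visible but not active for $F'$. Hence $f-f'$ is supported on nodes that are exceptional for $F'$. Lemma \ref{change}(ii), applied to $f$ and to $f'$, gives $\|f-f'\|_{(R)}\le2R$. By the Cauchy--Schwarz inequality and the definition of $W_m$, we obtain $|(f-f')(x)|\le\ee\,T_{F'}(x)^{1/2}$. Therefore
$$P_F\le\bigl(\sqrt{(1+\ee)P_{F'}}+\ee\sqrt{T_{F'}}\bigr)^2\le(1+\ee)^2P_{F'}+(\ee+\ee^2)T_{F'} .$$
Adding $T_F\le T_{F'}$ finishes the proof.
\end{proof}

\subsection{The norm}
Let $M_n(x)$ be the supremum of $Q_F(x)$ over the frames of order at most $n$. Define
$$\|x\|^2=\sum_{n\ge0}w_nM_n(x),\qquad w_n=\frac1{\varphi(n)}-\frac1{\varphi(n+1)} .$$
The weights satisfy
\begin{equation}\label{weights}
\sum_nw_n=1,\qquad\sum_nw_ng_n\le2,\qquad\sum_nw_nM_{n+k}(x)\le\varphi(k)\|x\|^2 .
\end{equation}
The second relation follows from $w_ng_n\le2(g_n^{-1}-g_{n+1}^{-1})$. For the third, note that $M_n(x)$ is non-decreasing in $n$, and write it as $\sum_{j\le n}\Delta_j$ with $\Delta_j\ge0$. Then
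$$\sum_nw_nM_{n+k}(x)=\sum_j\frac{\Delta_j}{\varphi((j-k)_+)}\le\varphi(k)\sum_j\frac{\Delta_j}{\varphi(j)}=\varphi(k)\|x\|^2.$$

\begin{proof}[Proof of Proposition \ref{space}]
We begin with (iii). Let $x$ be supported on the nodes of a thread $s$. For the frame $F=(\{s\},\varnothing)$ put $h(\nu)=x(\nu)\zeta$ and $f=(1-L)^{-1}h\in\mch_{\{s\}}$. No node of $s$ lies in the support of a child. So $E_F(f)=\|x\|_2^2$ and $\langle f(x),\zeta\rangle=\|x\|_2^2$. This gives $\|x\|\ge\|x\|_2$.

Now let $F$ be any frame containing $s$, and use the orientation that Lemma \ref{orient} provides for $s$. If $E_F(f)\le1$, the energy of $f$ for this orientation is at most $1+\ee$, by Lemma \ref{change}(i). Moreover, $f=h$ on the nodes of $s$. By \eqref{lower},
\begin{equation}\label{chain}
P_F(x)\le(1+\ee)\|x\|_2^2 .
\end{equation}
Adding $s$ to a frame of order at most $n$ gives a frame of order at most $n+2$. If $x$ is tame, Lemmas \ref{mono} and \ref{small} therefore yield
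$$M_n(x)\le(1+\ee)^2\bigl((1+\ee)\|x\|_2^2+\ee^2g_n\bigr).$$
With \eqref{weights} this proves (iii). Each $\be_\nu$ is a multiple of a tame vector, so $\|\cdot\|$ is a finite seminorm and $\|\be_\nu\|\ge1$.

(i) Let $\mathcal K$ be an initial segment of our list of $\mcn$, and let $F=(S,Z)$ have order at most $n$. For $s\in S$, consider all the nodes in the infinite history of $s$, whichever vertex emits them. If some of them lie outside $\mathcal K$, add the length of the first such node to $Z$. We obtain a frame $F'$ of order at most $n+1$. A link that is active for $F'$ has either all or none of its nodes in $\mathcal K$. Hence
$$E_{F'}(f)=E_{F'}(1_{\mathcal K}f)+E_{F'}(1_{\mcn\setminus\mathcal K}f)\ge E_{F'}(1_{\mathcal K}f).$$
It follows that $Q_{F'}(1_{\mathcal K}x)\le Q_{F'}(x)$. By Lemma \ref{mono}, $M_n(1_{\mathcal K}x)\le(1+\ee)^2M_{n+1}(x)$. Now \eqref{weights} gives $\|1_{\mathcal K}x\|^2\le(1+\ee)^2\varphi(1)\|x\|^2$. This proves (i), and it also shows that $\|\cdot\|$ is a norm.

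(ii) For each choice of signs $\theta\in\{-1,1\}^k$ let $F_\theta$ be a frame of order at most $n$. Their union $F$ has order at most $n+k$. By Lemma \ref{mono} and the parallelogram law for $Q_F$,
$$\mathbb E\,Q_{F_\theta}\Bigl(\sum\theta_ix_i\Bigr)\le(1+\ee)^2\,\mathbb E\,Q_F\Bigl(\sum\theta_ix_i\Bigr)=(1+\ee)^2\sum Q_F(x_i).$$
Hence $\mathbb E\,M_n(\sum\pm x_i)\le(1+\ee)^2\sum M_{n+k}(x_i)$. Choosing instead one frame for each $x_i$ gives $\sum M_n(x_i)\le(1+\ee)^2\,\mathbb E\,M_{n+k}(\sum\pm x_i)$. Multiply by $w_n$, sum over $n$, and use \eqref{weights}.

(iv) Put $x=x_{s,s'}$ and $x'=x_{s',s}$. Let $\ell_1,\ell_2,\dots$ be the successive links on the edge joining $s$ to $s'$. Let $\mu_i$ be their meshes, and let $\sigma_i$ and $\tau_i$ be their halves on $s$ and on $s'$. Let $j\ge0$ be maximal such that all nodes of $\ell_1,\dots,\ell_j$ lie in the supports of $x$ and $x'$. One of these two vectors stops before its half of $\ell_{j+1}$ is complete. Abandoned rounds have total weight at most $2\eta_1$, so $\sum_{i\le j}\mu_i\ge1-3\eta_1$. Consequently, the parts of $x$ and $x'$ outside $\ell_1,\dots,\ell_j$ each have squared Euclidean norm at most $4\eta_1\le\ee^2$.

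Let $F$ be a frame of order at most $n+2$ that contains $s$ and $s'$. All the $\ell_i$ are visible. Let $\mathcal A$ be the set of $i\le j$ for which $\ell_i$ is active, and put
$$y=\sum_{i\in\mathcal A}\sqrt{\mu_i}\,\sigma_i,\qquad y'=\sum_{i\in\mathcal A}\sqrt{\mu_i}\,\tau_i .$$
The nodes of an inactive $\ell_i$ are exceptional, and $W_m\ge1$. By Lemma \ref{small}, $\|x-y\|_2^2\le\ee^2+T_F(x)\le2\ee^2g_n$, and likewise for $x'-y'$. By \eqref{chain}, both $P_F(x-y)^{1/2}$ and $P_F(x'-y')^{1/2}$ are at most $\frac32\ee\sqrt{g_n}$.

To estimate $P_F(y-y')$, let $E_F(f)\le1$ and again use the orientation associated with $s$. For $i\in\mathcal A$ the parent is $\sigma_i$, and $f(\sigma_i)=h(\sigma_i)$. Thus
$$\langle f(\sigma_i)-f(\tau_i),\zeta\rangle=\langle h(\sigma_i),\zeta-N^T\zeta\rangle-\langle D^{-1}h(\tau_i),D\zeta\rangle .$$
By \eqref{lower} and Lemma \ref{change}(i), both $\sum|h(\sigma_i)|^2$ and $\sum|D^{-1}h(\tau_i)|^2$ are at most $1+\ee$. Lemma \ref{matrix} and the Cauchy--Schwarz inequality give
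$$P_F(y-y')^{1/2}\le2\ee\sqrt{1+\ee}\,\Bigl(\sum_{i\in\mathcal A}\mu_i\Bigr)^{1/2}\le3\ee .$$
Therefore $P_F(x-x')\le36\ee^2g_n$. Also $T_F(x-x')=T_F(x)+T_F(x')\le2\ee^2g_n$.

Every frame of order at most $n$ is contained in such an $F$. Lemma \ref{mono} now gives $M_n(x-x')\le40\ee^2g_n$, and \eqref{weights} gives $\|x-x'\|^2\le80\ee^2$. This proves (iv).
\end{proof}

\end{document}
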